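# On the Parametrization of Characters of Finite Reductive Groups by Cyclotomic Hecke Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Broué and Malle conjectured that the endomorphism algebra of the Deligne–Lusztig cohomology attached to a unipotent $d$-cuspidal pair is a cyclotomic Hecke algebra. We prove this for every simple algebraic group over $\mathbf F_q$, every $q$ and every $d\ge2$, with a braid group action as predicted by Broué and Michel. We also give a presentation of the endomorphism algebra for arbitrary $d$-cuspidal pairs. As a consequence, all irreducible characters of a finite reductive group have a parametrization compatible with Lusztig induction from $d$-split Levi subgroups.

## 1. Introduction

### 1.1.
Let $\mathbf G$ be a connected reductive group over $\mathbf F_q$ with Frobenius endomorphism $F$. Plain letters denote groups of rational points, so $G=\mathbf G^F$. Representations and sheaves have coefficients in $k=\overline{\mathbb Q}_\ell\simeq\mathbb C$, where $\ell\nmid q$. We write $\mathcal E(\mathbf G)$ for the set of irreducible characters of $G$.

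Parabolic induction divides $\mathcal E(\mathbf G)$ into series. Each series is parametrized by the simple modules of an endomorphism algebra, which is a Hecke algebra (cf. [HL]). Pan [Pa] showed how rigid this structure is. For symplectic and orthogonal groups in odd characteristic, a Lusztig parametrization compatible with parabolic induction is determined by its values on certain basic characters, and these can be fixed by the theta correspondence.

Parabolic induction is the case $d=1$ of Lusztig induction from $d$-split Levi subgroups. Broué, Malle and Michel [BMM] found, by a case-by-case computation, that the unipotent characters are organized in the same way for every $d$. Two questions arise. Do these parametrizations also come from Hecke algebras? Do they extend to all irreducible characters? We answer both affirmatively.

### 1.2.
Fix $d\ge2$, and put $\theta=2\pi/d$ and $\zeta=e^{i\theta}$. For an $F$-stable Levi subgroup $\mathbf L$, let
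$$V_{\mathbf L}=\{\lambda\in X_*(Z^\circ(\mathbf L))\otimes\mathbb C\mid F\lambda=q\zeta\lambda\}.$$
Let $V^\circ_{\mathbf L}$ be the subset on which no root outside $\mathbf L$ vanishes. The subgroup $\mathbf L$ is *$d$-split* exactly when $V^\circ_{\mathbf L}\neq\emptyset$.

Call $\lambda\in V^\circ_{\mathbf L}$ *admissible* if $\operatorname{Re}\alpha(\lambda)\ne0$ for all roots $\alpha$ outside $\mathbf L$. The roots with $\operatorname{Re}\alpha(\lambda)>0$ then define a parabolic subgroup $\mathbf P_\lambda=\mathbf L\mathbf U_\lambda$, and $F(\mathbf U_\lambda)=\mathbf U_{\zeta\lambda}$. For a representation $\chi$ of $L$, put
$$Y_\lambda=\{g\mathbf U_\lambda\mid g^{-1}F(g)\in\mathbf U_\lambda\mathbf U_{\zeta\lambda}\},\qquad H_\lambda=\bigoplus_jH^j_c(Y_\lambda),\qquad H_\lambda(\chi)=H_\lambda\otimes_{kL}\chi .$$

The Euler characteristic of $H_\lambda(\chi)$ is the Lusztig induction $R_{\mathbf L}^{\mathbf G}\chi$. We always form it with these parabolic subgroups; the choice is immaterial if $q>2$ [BoM] or if $\chi$ is unipotent [BMM]. A pair $(\mathbf L,\chi)$, with $\mathbf L$ $d$-split and $\chi\in\mathcal E(\mathbf L)$, is *$d$-cuspidal* if $\chi$ is orthogonal to everything induced from proper $d$-split Levi subgroups of $\mathbf L$. Put
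$$N_\chi=N_G(\mathbf L,\chi),\qquad W_\chi=N_\chi/L,\qquad B_\chi=\pi_1(V^\circ_{\mathbf L}/W_\chi).$$

The complement of $V^\circ_{\mathbf L}$ is a union of hyperplanes $\mathfrak h$. Let $e_{\mathfrak h}$ be the order of the pointwise stabilizer of $\mathfrak h$ in $W_\chi$, and let $\mathbf M_{\mathfrak h}\supset\mathbf L$ be the Levi subgroup whose roots are those vanishing on $\mathfrak h$. A *meridian* of $\mathfrak h$ is an element of $B_\chi$ that goes once around the image of $\mathfrak h$. In Section 2 we define a projective action of $B_\chi$ on $H_\lambda(\chi)$.

**Theorem 1.1.** *Let $(\mathbf L,\chi)$ be a $d$-cuspidal pair of $\mathbf G$.*

1. *No irreducible character of $G$ occurs in two different degrees of $H_\lambda(\chi)$.*
2. *The algebra $\operatorname{End}_G H_\lambda(\chi)$ has dimension $|W_\chi|$ and is spanned by the image of $B_\chi$.*
3. *It is the quotient of a twisted group algebra of $B_\chi$ by one polynomial relation of degree $e_{\mathfrak h}$ for each meridian of each $\mathfrak h$. It is a crossed product of a Hecke algebra of a normal reflection subgroup $W_1\subset W_\chi$ with $W_\chi/W_1$.*

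For a unipotent character $\rho$, let $a_\rho$ and $A_\rho$ be the valuation and the degree of its degree polynomial.

**Theorem 1.2.** *Suppose that $\mathbf G$ is simple modulo its center and that $\chi$ is unipotent. Then $\operatorname{End}_GH_\lambda(\chi)$ is the Hecke algebra of the complex reflection group $W_\chi$ with relations*
$$\prod_{j=0}^{e_{\mathfrak h}-1}\Bigl(T_{\mathfrak h}-\exp(2\pi ij/e_{\mathfrak h})\,(\zeta^{-1}q)^{-(a_{\rho_j}+A_{\rho_j})/e_{\mathfrak h}}\Bigr)=0 .$$
*Here $T_{\mathfrak h}$ is a scalar multiple of the operator of a meridian, and the $\rho_j$ are the constituents of $R_{\mathbf L}^{\mathbf M_{\mathfrak h}}\chi$, numbered independently of $q$.*

Let $\mathcal E(\mathbf G,(\mathbf L,\chi))$ denote the set of constituents of $R^{\mathbf G}_{\mathbf L}\chi$.

**Theorem 1.3.** *The sets $\mathcal E(\mathbf G,(\mathbf L,\chi))$, indexed by the $G$-classes of $d$-cuspidal pairs, partition $\mathcal E(\mathbf G)$. For each such pair there are bijections with signs*
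$$\mathcal L^{\mathbf M}\colon\operatorname{Irr}(N_M(\mathbf L,\chi)\mid\chi)\longrightarrow\pm\,\mathcal E(\mathbf M,(\mathbf L,\chi)),$$
*for all $d$-split $\mathbf M\supset\mathbf L$, such that $R_{\mathbf M}^{\mathbf G}\circ\mathcal L^{\mathbf M}=\mathcal L^{\mathbf G}\circ\operatorname{Ind}$.*

There is no hypothesis on $q$ or on the center of $\mathbf G$. We do not treat the Suzuki and Ree groups, and we do not compute the degree in which a given character occurs.

### 1.3.
For unipotent $\chi$, Theorems 1.1 and 1.2 were conjectured by Broué and Malle [BMa]. The form involving braid groups is due to Broué and Michel [BMi] when $\mathbf L$ is a torus, and to Digne and Michel [DM3] in general. The model is Lusztig's treatment of Coxeter varieties [L1]. Parts of the conjecture were proved for further families in [DMR], [DM2], [Du] and [BDR].

Eteve [E2] has recently proved the disjointness statement for the varieties attached to roots of the full twist. We do not use his theorem, since we need a bound for arbitrary $d$-cuspidal pairs. The main new assertion here is the determination of the endomorphism algebra. Theorem 1.3 is due to [BMM] for unipotent characters; for earlier results on other characters see [CE], [KM] and [Ro].

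The proof compares two estimates. The upper bound for $\dim\operatorname{End}_GH_\lambda(\chi)$ comes from filtering the Hecke category by the length of braids. The lower bound comes from a Gram matrix of Lefschetz numbers, which we show to be triangular by shortening loops.

Several ingredients are borrowed:

- the use of eigenvectors and straight paths follows He and Nie [HN];
- the ordering by inner products imitates Picard–Lefschetz theory, as in [Gr];
- Deligne–Lusztig induction is treated as a trace on the Hecke category, as in [E1];
- our rotations are the cyclic shift morphisms of [BMi] and [DMR];
- in rank one our Lefschetz argument is that of [L1].

### 1.4.
Section 2 constructs the braid operators. Section 3 constructs bases of the Hecke category, and Section 4 deduces the upper bound. Section 5 proves parts 1 and 2 of Theorem 1.1. Section 6 proves part 3 and Theorem 1.3. The last section proves Theorem 1.2 and illustrates it for classical groups.

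## 2. Braid Operators

### 2.1. Rotations
Fix a $d$-split Levi subgroup $\mathbf L$. Let $\mathbf U,\mathbf U',\mathbf U''$ be unipotent radicals of parabolic subgroups with Levi factor $\mathbf L$, and assume $\mathbf U\cap\mathbf U''\subset\mathbf U'$. Then $\mathbf U'=(\mathbf U'\cap\mathbf U)(\mathbf U'\cap\mathbf U'')$, which gives the following.

**(2.1)** Two cosets $g\mathbf U$ and $g''\mathbf U''$ meet if and only if some coset of $\mathbf U'$ meets both. That coset is unique, and equals $h\mathbf U'$ for any $h\in g\mathbf U\cap g''\mathbf U''$.

This applies to the groups $\mathbf U_{e^{it}\lambda}$ at three times $t\le t'\le t''\le t+\pi$.

For $\lambda\in V^\circ_{\mathbf L}$, consider families of cosets $c_t\in\mathbf G/\mathbf U_{e^{it}\lambda}$, indexed by the real $t$ for which $e^{it}\lambda$ is admissible. We require that $c_{t+\theta}=F(c_t)$, and that $c_t$ meets $c_{t'}$ whenever $|t-t'|\le\pi$. By (2.1), evaluation at any one $t$ is a bijection from the set of such families onto $Y_{e^{it}\lambda}$.

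For admissible $\lambda$ and $e^{it}\lambda$ with $t\ge0$, we thus obtain morphisms
$$r_t\colon Y_\lambda\to Y_{e^{it}\lambda},\qquad r_tr_{t'}=r_{t+t'},\qquad r_\theta=F .$$
They are universal homeomorphisms, so they induce isomorphisms in cohomology.

On the open set where $e^{it}\lambda$ is admissible, the variety $Y_{e^{it}\lambda}$ is locally constant in $\lambda$. On the overlap of two such sets the map $r_{t'-t}$ is locally constant too, since it is defined by finitely many parabolic subgroups. Gluing gives a local system $\lambda\mapsto H_\lambda$ of graded $G$-modules on $V^\circ_{\mathbf L}$.

Let $n\in N_G(\mathbf L)$, and let $\gamma$ be a path from $\lambda$ to $n\mu$. Define $T(\gamma,n)\colon H_\mu\to H_\lambda$ to be pull-back by the right translation $n\colon Y_{n\mu}\to Y_\mu$, followed by transport back along $\gamma$. Then
$$T(\gamma,n)T(\gamma',n')=T(\gamma\cdot n\gamma',nn').$$
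Constant paths give a left action of $L$, for which $H_\lambda(\chi)=(H_\lambda\otimes\chi)^L$.

Let $\chi$ be irreducible. Consider the pairs $(n,f)$, where $n\in N_\chi$ and $f\chi(l)f^{-1}=\chi(nln^{-1})$ for all $l\in L$. Modulo the pairs $(l,\chi(l))$, they form a central extension $\widehat W$ of $W_\chi$ by $k^\times$. The group $\widehat B=B_\chi\times_{W_\chi}\widehat W$ acts on $H_\lambda(\chi)$ by $T(\gamma,n)\otimes f$.

More generally, a path $\gamma$ from $\lambda$ to a point of $W_\chi\mu$ gives an isomorphism $T_\gamma\colon H_\mu(\chi)\to H_\lambda(\chi)$, defined up to a nonzero scalar. It preserves degrees and commutes with $G$.

### 2.2. Transitivity
For $z\in V_{\mathbf L}$, let $\mathbf M=\mathbf M_z$ be the Levi subgroup whose roots are those vanishing at $z$. Then $z\in V^\circ_{\mathbf M}$, and the stabilizer of $z$ in $N_G(\mathbf L)$ is $N_M(\mathbf L)$. In particular $W_\chi$ acts freely on $V^\circ_{\mathbf L}$.

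For admissible $z$ and admissible $\lambda$ near $z$, multiplication gives the usual isomorphism $Y^{\mathbf G}_z\times^MY_\lambda^{\mathbf M}\simeq Y^{\mathbf G}_\lambda$. It sends cosets that meet to cosets that meet, so it commutes with rotations by (2.1). Hence
$$H_\lambda^{\mathbf G}\simeq(H_z^{\mathbf G}\otimes H_\lambda^{\mathbf M})^M\tag{2.2}$$
as local systems in $(z,\lambda)$, for $z\in V^\circ_{\mathbf M}$ and $\lambda$ near $z$. This is equivariant for $N_G(\mathbf L)\cap N_G(\mathbf M)$, which acts on the second factor by conjugation.

### 2.3. A vanishing lemma
We write $\operatorname{str}$ for the alternating sum of traces on a graded space.

**Lemma 2.1.** *Let $0\ne z\in V^\circ_{\mathbf M}$ and $n\in N_G(\mathbf M)$ satisfy $nz=e^{it}z$ with $0<t<2\pi$. Let $\gamma$ be the rotation of $z$ through the angle $t$. Then $\operatorname{str}(T(\gamma,n),H_z)=0$.*

*Proof.* We may assume that $z$ is admissible. The operator is induced by the endomorphism $f(y)=r_t(y)n$ of $Y=Y_z$.

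Suppose that $f$ fixes a point, with associated family $(g_s\mathbf U_{e^{is}z})$. Put $\mathbf Q_s={}^{g_s}\mathbf P_{e^{is}z}$, so that $\mathbf Q_t=\mathbf Q_0$. If $t\le\pi$, we may take $g_t=g_0$. If $t>\pi$, we may take $g_t=g_\pi$, and $\mathbf Q_\pi$ is opposite to $\mathbf Q_0=\mathbf Q_t$. In both cases $\mathbf P_{nz}=\mathbf P_z$. Hence $n\in M$ and $nz=z$, a contradiction. So $f$ has no fixed point.

Some power $f^m$ is a Frobenius endomorphism of $Y$. Choose a compactification $Y'$ over the corresponding field, and let $\overline Y$ be the closure of $Y$ embedded in $Y'^m$ by $(1,f,\dots,f^{m-1})$. Then $f$ extends to a bijective endomorphism of $\overline Y$ whose $m$-th power is Frobenius.

Let $\mathcal I_0$ be the ideal of the boundary, and put $\mathcal I=\prod_{j=0}^{m-1}f^{j*}\mathcal I_0$. Then $f^*\mathcal I\subset\mathcal I\mathcal I_0$, and $\mathcal I_0^a\subset\mathcal I$ for some $a$. Therefore $(f^*\mathcal I)^a\subset\mathcal I^{a+1}$, which means that $f$ is contracting near the boundary.

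By [Va, Theorem 2.1.3], the local terms of the Lefschetz–Verdier formula along the boundary then depend only on the restriction of the sheaf to the boundary. For the extension by zero of the constant sheaf they vanish. There are no other local terms. ∎

## 3. Straight Braids in the Hecke Category

### 3.1. The Hecke category
Fix an $F$-stable Borel pair $\mathbf T\subset\mathbf B$, with Weyl group $(W,S)$ and Artin group $\mathrm{Br}$. For $I\subset S$ we use the standard notation $\mathbf P_I=\mathbf L_I\mathbf U_I$, $W_I$ and $\mathrm{Br}_I$. The image of a braid $\beta$ in $W$ is $\bar\beta$. For a reduced expression $w=s_1\cdots s_r$, put $\underline w=\mathbf s_1^{-1}\cdots\mathbf s_r^{-1}$. Angle brackets denote the generated thick subcategory.

Choose $n_0$ prime to $q$ and divisible by all $|\mathbf T^{wF}|$. Let $\widetilde{\mathbf B}\to\mathbf B$ be the pull-back of the isogeny $t\mapsto t^{n_0}$ of $\mathbf T$. Put $\mathcal B=[\mathbf G/\widetilde{\mathbf B}]$ and
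$$\mathcal H=D^b_{\mathbf G}(\mathcal B\times\mathcal B)=D^b(\widetilde{\mathbf B}\backslash\mathbf G/\widetilde{\mathbf B}),$$
with convolution $*$. This is the sum of the monodromic Hecke categories for the Kummer local systems of order dividing $n_0$. Let $\Delta_w$ and $\nabla_w$ be the $!$- and $*$-extensions of the sum of these local systems on $\mathbf Bw\mathbf B$, shifted by the length of $w$. The following facts are standard (cf. [LY, §3]).

- **(H1)** There is a multiplicative assignment $\beta\mapsto\Delta_\beta$ on $\mathrm{Br}$. It sends $1$ to the unit, the positive lift of $w$ to $\Delta_w$, and $\underline w$ to $\nabla_w$.
- **(H2)** The cone of $\Delta_s\to\nabla_s$ lies in $\langle\Delta_1\rangle$. Consequently, if for each $w$ in a lower Bruhat ideal we lift a reduced word with arbitrary exponents $\pm1$, the resulting objects generate the same subcategory as the $\Delta_w$ in that ideal.
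- **(H3)** The subcategory $\mathcal H_I=\langle\Delta_\beta:\beta\in\mathrm{Br}_I\rangle$ is the Hecke category of $\mathbf L_I$. Restriction to $\mathbf P_I$ is an $\mathcal H_I$-linear left adjoint $\operatorname{pr}_I$ of the inclusion. Its kernel is $\langle\Delta_w:w\notin W_I\rangle$.

Suppose that thick subcategories $\mathcal C_1,\dots,\mathcal C_r$ generate an idempotent complete triangulated category, and that $\operatorname{Hom}(\mathcal C_i,\mathcal C_j)=0$ for $i<j$. Then every object has a functorial filtration whose $i$-th cone lies in $\mathcal C_i$.

We call $C_1,\dots,C_r$ an *$\mathcal H_I$-basis* of $\mathcal H$ if each functor $h\mapsto h*C_i$ is fully faithful on $\mathcal H_I$ and the images form such a sequence. The cones of an object $X$ are then $c_i(X)*C_i$, with *coefficients* $c_i(X)\in\mathcal H_I$.

### 3.2. The length filtration
Let $E=X_*(\mathbf T)\otimes\mathbb C$, on which $F$ acts as $q\sigma$. Let $(\ ,\ )$ be the real part of a Hermitian product invariant under $W$ and $\sigma$. Let $\widetilde E$ be the universal cover of the complement of the root hyperplanes, with its length metric. Let $\widehat E$ be its completion, and write $x\mapsto\bar x$ for the projection to $E$.

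Fix a lift of the convex set of vectors with strictly dominant real part. The group $\mathrm{Br}\rtimes\langle\sigma\rangle$ then acts on $\widehat E$ by isometries; our convention is that $\mathbf s$ is the *clockwise* half-turn. Multiplication by $e^{it}$ lifts to a commuting isometric flow $x\mapsto x\cdot t$.

A point $x$ in the closure of the fixed lift is *standard of type $I$* if $\bar x$ and $\operatorname{Re}\bar x$ both have stabilizer $W_I$. Its stabilizer in $\mathrm{Br}$ is $\mathrm{Br}_I$.

Take an open ball centered at $\bar z$ that meets only hyperplanes through $\bar z$. The points $z$ over $\bar z$ correspond to the components of its preimage in $\widetilde E$. This has three consequences:

- every point near $z$ is joined to $z$ by a lifted segment;
- the stabilizer $\mathrm{Br}_z$ is transitive on the nearby points over a given $W_{\bar z}$-orbit;
- $\widehat E\to E$ is a covering over each stratum of the arrangement.

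A braid $\beta$ is *straight* for $(x,y)$ if the segment $[\bar x,\bar\beta\bar y]$ lifts to a path of the same length from $x$ to $\beta y$.

**(3.1)** For generic $a,b\in\widetilde E$ near $z$, the straight braids for $(a,b)$ over $W_{\bar z}$ generate $\langle\Delta_\beta:\beta\in\mathrm{Br}_z\rangle$.

Indeed, after rotating and acting by braids, we may assume that $z,a,b$ are standard. The real part of a segment crosses each wall at most once, so (H2) applies.

Put $[x,y]=\frac12\bigl(|\bar x|^2+|\bar y|^2-\operatorname{dist}(x,y)^2\bigr)$, so that $[x,y]\le(\bar x,\bar y)$. Since $\widehat E$ is a metric cone, we have $[x,y]=|\bar x||\bar y|\cos\angle(x,y)$, where $\angle\in[0,\pi]$ is invariant under scaling and satisfies the triangle inequality.

Put $a_v=a_v(x,y)=(\bar x,v\bar y)$ for $v\in W$, and
$$\mathcal H^{>c}(x,y)=\langle\Delta_\beta:[x,\beta y]>c\rangle .$$
Define $\mathcal H^{\ge c}$ likewise. When $c=a_v$ we write $\mathcal H^{>v}$ and $\mathcal H^{\ge v}$. For a thick subcategory $\mathcal J\ne\mathcal H$, consider the continuous function
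$$g_{\mathcal J}(x,y)=\sup\{[x,\beta y]:\Delta_\beta\notin\mathcal J\}.$$

**Lemma 3.1.** *The supremum is attained at a straight braid.*

*Proof.* Call $\beta$ bad if $\Delta_\beta\notin\mathcal J$. Let $D(z)$ be the infimum of $\operatorname{dist}(z,\beta y)$ over bad $\beta$, and put $r=D(x)$. Consider the $\bar z\in E$ for which there are $z_n\in\widetilde E$ with
$$\bar z_n\to\bar z,\qquad\operatorname{dist}(x,z_n)\to t:=|\bar x-\bar z|,\qquad D(z_n)\to r-t .$$
They form a compact set containing $\bar x$. Choose one with $t$ maximal.

Suppose $t<r$, and take a small $\epsilon>0$. Choose almost shortest paths from $x$ to $z_n$, and from $z_n$ to a point $\beta_ny$ with $\beta_n$ bad. Let $b_n$ and $b'_n$ be generic points on them, at distance $\epsilon+o(1)$ before and after $z_n$. (If $t=0$, take $b_n=z_n$.)

By (3.1), there is a straight braid $\alpha_n$ for $(b_n,b'_n)$, over some $u\in W_{\bar z}$, such that $\alpha_n\beta_n$ is bad. Pass to a subsequence with $u$ constant, $\bar b_n\to b$ and $\bar b'_n\to b'$. The definition of $r$ forces $|b-ub'|\ge|b-\bar z|+\epsilon$, whereas $|ub'-\bar z|\le\epsilon$. So $ub'$ prolongs the segment $[\bar x,\bar z]$ by $\epsilon$. The points $\alpha_nb'_n$ then contradict the maximality of $t$.

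Thus $t=r$. There are therefore bad braids $\beta_n$ over a fixed $v$ with $\operatorname{dist}(x,\beta_ny)\to r=|\bar x-v\bar y|$. Subdivide $[\bar x,v\bar y]$ so that, of any two consecutive points, one lies in a ball about the other as described above. For large $n$, an almost shortest path to $\beta_ny$ passes close to a lift of each subdivision point. Consecutive lifts are joined by lifted segments, so $\beta_n$ is straight. ∎

**Corollary 3.2.** *The categories $\mathcal H^{>c}(x,y)$ and $\mathcal H^{\ge c}(x,y)$ are generated by the straight braids satisfying the defining inequality. If $(x,y,c)$ varies continuously and the set $\{u:a_u>c\}$ is constant, then $\mathcal H^{>c}(x,y)$ is constant.*

*Proof.* The first assertion is immediate from Lemma 3.1. For the second, $\mathcal H^{>c}\subset\mathcal J$ means $g_{\mathcal J}\le c$. Since $g_{\mathcal J}$ takes its values among the $a_u$, this condition is open and closed. ∎

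**Lemma 3.3.** *Fix $x\in\widehat E$ and $v\in W$, and let $y_t$ be a generic path in $\widetilde E$. Follow a lift of $[\bar x,v\bar y_t]$ starting at $x$, keeping its initial part continuous in $t$. The resulting straight braid changes at finitely many times. At each of them it changes from $\mathbf t^{\mp1}\beta_0$ to $\mathbf t^{\pm1}\beta_0$, where $\mathbf t$ is conjugate to a generator and $[x,\beta_0y_t]>a_v(x,y_t)$.*

*Proof.* A change occurs when the interior of the segment crosses a single hyperplane. Before and after the crossing, the lift turns about that hyperplane through opposite angles $\mp\pi$. The braid $\beta_0$ corresponds to the angle $0$, that is, to the path reflected in the hyperplane. This path has the same length and has a corner, so it can be shortened. ∎

By (H2), the two objects in Lemma 3.3 are related by a morphism whose cone lies in $\langle\Delta_{\beta_0}\rangle$. The same holds for their inverses, with $\beta_0^{-1}$ in place of $\beta_0$.

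### 3.3. The opposite filtration

**Lemma 3.4.** *Let $y$ be standard of type $J$ over $\mu$. Let $y_0$ be standard of type $K$ over $\mu+\nu$, where $\nu$ is small, or arbitrary if $\mu=0$. Let $y_1$ be the end of the lift from $y_0$ of the path $\mu+e^{it}\nu$, $0\le t\le\pi$. Then*
$$\mathcal H^{>1}(y_0,y_1)=\langle\Delta_u:u\in W_J\smallsetminus W_K\rangle ,$$
*where $1$ denotes the identity of $W$.*

*Proof.* The set $\{u:a_u>a_1\}$ is $W_J\smallsetminus W_K$. By Corollary 3.2 we may shrink the imaginary parts of $\mu$ and $\nu$ to zero. Then $y_1=\mathbf w_J^{-1}y'$, where $y'$ is standard and $\mathbf w_J$ is the positive lift of the longest element $w_J$ of $W_J$.

Perturb $y_0$ and $y'$ to generic standard points. Corollary 3.2 and (H2) identify our category with $\langle\nabla_u:u\in W_J\smallsetminus W_Kw_J\rangle*\Delta_{w_J}$. Finally, $\nabla_u*\Delta_{w_J}\simeq\Delta_{uw_J}$. ∎

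From now on $x$ is standard of type $I\ne S$, and $\bar y\neq0$. Put $y^\dagger=y\cdot(-\pi)$. We claim that
$$[x,\beta y]+[x,\beta'y^\dagger]>0\quad\Longrightarrow\quad\operatorname{pr}_I\Delta_{\beta\beta'^{-1}}=0\quad\Longrightarrow\quad\operatorname{Hom}(\Delta_\beta,\mathcal H_I*\Delta_{\beta'})=0.\tag{3.2}$$
The hypothesis says that $\angle(x,\beta y)+\angle(\beta y,\beta\beta'^{-1}x\cdot\pi)<\pi$. Hence $\Delta_{\beta\beta'^{-1}}\in\mathcal H^{>1}(x,x\cdot\pi)$. This category is $\ker\operatorname{pr}_I$, by Lemma 3.4 with $\mu=0$.

**Lemma 3.5.** *Put $g(t)=g_{\mathcal J}(x,y\cdot(-t))$. Then $g(0)+g(\pi)\ge0$. If equality holds, then $g(t)=(\bar x,e^{-it}u\bar y)$ on $[0,\pi]$ for a fixed $u\in W$.*

*Proof.* The function $g$ is continuous and piecewise of the stated form. Hence $g''+g$ is a sum of point masses.

Suppose first that $y\in\widetilde E$. Given $t_0$, take a lifted segment realizing $g(t_0)$. Keep it fixed up to a point near its end, and join that point to the moving endpoint. This gives a smooth lower bound for $g$ near $t_0$, with equality at $t_0$. So all the masses are nonnegative. By continuity, $g''+g\ge0$ for every $y$.

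Both assertions now follow from $\int_0^\pi(g''+g)\sin t\,dt=g(0)+g(\pi)$. ∎

By (3.2), there are no nonzero morphisms from $\mathcal H^{>c}(x,y)$ to $\mathcal H^{\ge-c}(x,y^\dagger)$. By Lemma 3.5 the two categories generate $\mathcal H$. Thus $\mathcal H$ has a semiorthogonal decomposition into the categories
$$\mathcal A_v=\mathcal H^{\ge v}(x,y)\cap\mathcal H^{\ge v}(x,y^\dagger),$$
one for each value of $a_v$, in decreasing order. The projection $\operatorname{gr}_v$ onto $\mathcal A_v$ kills
$$\mathcal J_v=\langle\mathcal H^{>v}(x,y),\mathcal H^{>v}(x,y^\dagger)\rangle .$$
It commutes with every exact functor preserving both filtrations. For $X\in\mathcal H^{\ge v}(x,y)$ and $X'\in\mathcal H^{\ge v}(x,y^\dagger)$ we have
$$\operatorname{Hom}(X,X')=\operatorname{Hom}(\operatorname{gr}_vX,\operatorname{gr}_vX').\tag{3.3}$$

### 3.4. A basis indexed by double cosets
Let $x,y$ be standard of types $I,J\ne S$, over $\lambda,\mu$. After a small rotation of $y$ we may assume the following.

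- **(G1)** Each open segment $(\lambda,v\mu)$ lies in one stratum, and $\lambda\notin\mathbb Rv\mu$.
- **(G2)** If $a_u=a_v$, then $(\lambda,e^{it}u\mu)=(\lambda,e^{it}v\mu)$ for all $t$.

Let $\xi\in W_I\backslash W/W_J$. By (G1), the lifts from $x$ of the segments $[\lambda,v\mu]$ with $v\in\xi$ form one $\mathrm{Br}_I$-orbit. The straight braids over $\xi$ therefore form one double coset $\mathrm{Br}_I\beta\,\mathrm{Br}_J$.

Choose $\beta$, with lifted segment $\gamma\colon[0,1]\to\widehat E$, so that $\gamma(\epsilon)$ and $\beta^{-1}\gamma(1-\epsilon)$ are standard for small $\epsilon$. Let their types be $K\subset I$ and $K'\subset J$. The stabilizer of $\gamma$ is $\mathrm{Br}_K=\beta\,\mathrm{Br}_{K'}\beta^{-1}$. Put $v=\bar\beta$ and $C_\xi=\operatorname{gr}_v\Delta_\beta$.

**Proposition 3.6.** *The objects $C_\xi*\Delta_u$, where $u\in W_J$ is minimal in $W_{K'}u$, form an $\mathcal H_I$-basis of $\mathcal H$. For $X\in\mathcal H_J$, the coefficients of $C_\xi*X$ lie in $\mathcal H_K$, and they vanish at the other double cosets.*

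*Proof.* Put $\nu=\epsilon v^{-1}\lambda$, and define $y_0,y_1$ as in Lemma 3.4. The point $y_0$ has type $K'$, and $\beta y_0$ is a positive multiple of a point of $\gamma$.

*Step 1: comparison with the opposite filtration.* Take a generic $\nu'$ very near $\nu$. Let $y'_t$, for $0\le t\le\pi$, be a lift of $e^{-it}\mu+\nu'$ starting near $y_0$. Then $\beta$ is straight for $(x,y'_0)$, the point $y'_t$ is near $y\cdot(-t)$, and $y'_\pi\cdot\pi$ is near $y_1$.

We claim that $\mathcal H^{>v}(x,y'_t)\subset\mathcal J_v$. We may assume $\mathcal J_v\ne\mathcal H$. Lemma 3.5 and (G2) give
$$g_{\mathcal J_v}(x,y\cdot(-t))=(\lambda,e^{-it}v\mu).$$
Along the segment from $y\cdot(-t)$ to $y'_t$, the function $g_{\mathcal J_v}$ is piecewise affine, with slopes $(\lambda,u\nu')\le(\lambda,v\nu')$. This proves the claim.

Lemma 3.3 now gives a straight braid $\beta'$ for $(x,y'_\pi)$, over $v$, with $\operatorname{gr}_v\Delta_{\beta'}\simeq C_\xi$. As $\epsilon$ is small, Corollary 3.2 gives $\Delta_{\beta'}\in\mathcal H^{\ge v}(x,y^\dagger)$.

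*Step 2: orthogonality.* By Corollary 3.2, $\mathcal H^{>v}(x,y_1)=\mathcal H^{>v}(x,y'_\pi\cdot\pi)$. By (3.2), this category has no nonzero morphisms to $\mathcal H_I*\Delta_{\beta'}$. We show that it contains:

- (a) $\Delta_\beta*\Delta_u$, for $u\in W_J\smallsetminus W_{K'}$;
- (b) $\Delta_{\beta''}$, for every straight braid $\beta''$ for $(x,y)$ over an element $v''\notin\xi$ with $a_{v''}=a_v$.

Assertion (a) follows from Lemma 3.4 and the triangle inequality, because $\angle(\lambda,v\bar y_0)+\angle(\bar y_0,\bar y_1)=\angle(\lambda,v\bar y_1)$.

For (b), put $\eta=\angle(y,y_1)$. Let $z$ be the point of the lifted segment of $\beta''$ at angle $\eta$ from $\beta''y$. Then $\angle(z,\beta''y_1)\le2\eta$.

No angle $\angle(\bar z,u\bar y_1)$ with $u\in W$ equals $2\eta$. Otherwise $u\mu=v''\mu$, and the directions of $\bar z$, $u\mu$, $u\bar y_1$ would lie in this order on a great circle. That forces $uv^{-1}\lambda=\lambda$, so $v''\in\xi$.

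By Corollary 3.2, $\Delta_{\beta''}$ therefore lies in the subcategory generated by the $\Delta_\alpha$ with $\angle(z,\alpha y_1)<2\eta$. These braids satisfy $\angle(x,\alpha y_1)<\angle(\lambda,v\bar y_1)$, which proves (b).

By (3.3) and (b), the objects belonging to different double cosets in $\mathcal A_v$ are orthogonal. By (a),
$$\operatorname{Hom}(\mathcal H_I*C_\xi*\Delta_u,\ \mathcal H_I*C_\xi*\Delta_{u'})=0$$
whenever $\operatorname{pr}_{K'}(\Delta_u*\Delta_{u'}^{-1})=0$. For minimal coset representatives this holds unless $u\le u'$. So we order the $u$ by decreasing length.

*Step 3: full faithfulness.* Replacing $y$ by $y'_0$ changes neither $\mathcal H^{>v}(x,y)$ nor $C_\xi$. We may therefore assume that $y$ is a generic point of $\widetilde E$. Step 1 applies to such a point. It gives $\beta'$, straight for $(x,y^\dagger)$, with $\operatorname{gr}_v\Delta_{\beta'}\simeq C_\xi$.

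By (3.3), the functor $\mathcal H_I\to\mathcal A_v$, $h\mapsto h*C_\xi$, has the left adjoint $\operatorname{pr}_I(-*\Delta_{\beta'}^{-1})$. The composite of the two is $\Theta(h)=h*\operatorname{pr}_I\Delta_{\beta\beta'^{-1}}$.

Move $y$ along a generic path until $v\bar y$ is near $i\lambda$, following $\beta$ and $\beta'$ as in Lemma 3.3. By (3.2), the object $\operatorname{pr}_I\Delta_{\beta\beta'^{-1}}$ does not change. At the end, $\beta y$ is near $x\cdot(\pi/2)$, so $\beta y^\dagger$ is near $x\cdot(-\pi/2)$. Thus $\beta$ is also straight for $(x,y^\dagger)$, and $\beta\beta'^{-1}\in\mathrm{Br}_I$. Hence $\Theta$ is an equivalence.

The counit $\Theta h\to h$ becomes a split epimorphism after applying $\Theta$, so it is one. Its source and target have endomorphism algebras of the same finite dimension. It is therefore an isomorphism, which proves full faithfulness.

*Step 4: generation.* By Corollary 3.2, the categories $\mathcal H_I*C_\xi*\mathcal H_J$ generate $\mathcal H$. The minimal $\Delta_u$ form an $\mathcal H_{K'}$-basis of $\mathcal H_J$. For $h\in\mathcal H_{K'}$ we have
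$$C_\xi*h\simeq(\Delta_\beta*h*\Delta_\beta^{-1})*C_\xi,$$
and the factor in parentheses lies in $\mathcal H_K$. The remaining assertions follow. ∎

## 4. An Upper Bound for the Endomorphism Algebra

### 4.1. Standard form
Let $\mathbf L$ be $d$-split and $\lambda$ admissible. After conjugation, $\mathbf P_\lambda=\mathbf P_I$ and $\mathbf L=\mathbf L_I$, with Frobenius $F_w=\operatorname{ad}(\dot w)F$. Here $w\sigma$ permutes the simple roots of $I$, and $w\sigma\lambda=\zeta\lambda$. The variety becomes
$$Y_\lambda=\{g\mathbf U_I\mid g^{-1}F(g)\in\mathbf U_I\dot wF(\mathbf U_I)\}.$$
Let $x$ be the standard point over $\lambda$, and put $\sigma_L=\underline w\sigma$. Then
$$\sigma_Lx=x\cdot\theta .\tag{4.1}$$
To see this, take a small real $w\sigma$-fixed vector $\nu$ that is positive on the simple roots of $I$. Since $\theta\le\pi$, the real part of the path $e^{it}\lambda+\nu$, $0\le t\le\theta$, crosses each wall at most once, and every crossing is counterclockwise. So the braid of this path is $\underline w$.

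The same path commutes with small motions of $\nu$. Hence conjugation by $\sigma_L$ permutes the generators of $\mathrm{Br}_I$ as $w\sigma$ permutes $I$.

We use functional notation for sheaves, with $\int$ for direct image with compact supports. Isomorphisms in this section are up to shift. Put $\mathcal B_L=[\mathbf P_I/\widetilde{\mathbf B}]$ and
$$\operatorname{ch}_L(h)=\int_{l\in\mathcal B_L}h(l^{-1}F_w(l))\in D^b(kL),\qquad h\in\mathcal H_I .$$
By our choice of $n_0$, $\operatorname{ch}_L(\Delta_u)=R\Gamma_c(Y^{\mathbf L}(u))$, where $Y^{\mathbf L}(u)$ is the usual torus covering of the Deligne–Lusztig variety $X^{\mathbf L}(u)$. By Verdier duality, $\operatorname{ch}_L(\nabla_u)$ is its dual.

### 4.2. A trace formula

**Proposition 4.1.** *Let $(C_i)$ be an $\mathcal H_I$-basis of $\mathcal H$, and let $A\in\mathcal H$. Put $\phi(X)=F^*(\Delta_{w^{-1}}*X*A)$. Then $R\Gamma_c(Y_\lambda)\otimes_{kG}\operatorname{ch}_G(A)$ is an iterated extension of shifts of the objects $\operatorname{ch}_L(c_i(\phi C_i))$, each occurring once.*

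*Proof.* Let $\mathcal K$ be the derived category of $\mathcal B\times\mathcal B$, equivariant for $\mathbf P_I\times_{\mathbf L}\mathbf P_I$. For $X,X'\in\mathcal H$, define $X\boxtimes X'\in\mathcal K$ by
$$(X\boxtimes X')(g,g')=\int_{l\in\mathcal B_L}X(g^{-1}l)\otimes X'(l^{-1}g').$$
Then $(X*h)\boxtimes X'\simeq X\boxtimes(h*X')$ for $h\in\mathcal H_I$.

Stratify the first factor by $\mathbf P_I$-orbits, indexed by the $u$ minimal in $W_Iu$. Each orbit is an affine space bundle over $\mathcal B_L$ whose fibers are the $\mathbf U_I$-orbits. So the category of each stratum is equivalent to $\mathcal H$.

Under this equivalence, $\Delta_{u^{-1}}\boxtimes X'$ and $\nabla_{u^{-1}}\boxtimes X'$ are the $!$- and $*$-extensions of $X'$. For the latter we use that $\mathcal B_L$ is proper and that the integrand is an external product locally over $\mathcal B_L$. Consequently
$$\operatorname{Hom}(\Delta_{u^{-1}}\boxtimes X',\nabla_{u'^{-1}}\boxtimes X'')=\delta_{uu'}\operatorname{Hom}(X',X'').$$

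Testing on the generating families $\Delta_{u^{-1}}*\mathcal H_I$ and $\nabla_{u^{-1}}*\mathcal H_I$, we see that the functors $-\boxtimes C_i$ are fully faithful. Their images are semiorthogonal and generate $\mathcal K$. Therefore the kernel $\mathrm{Av}\in\mathcal K$ of averaging over $\mathbf U_I$ has a filtration with cones $D_i\boxtimes C_i$, for certain $D_i\in\mathcal H$.

Composition of kernels gives a right action of $\mathcal K$ on $\mathcal H=D^b_{\mathbf P_I}(\mathcal B_L\times\mathcal B)$. The kernel $\mathrm{Av}$ acts as the identity, and $D_i\boxtimes C_i$ sends $X$ to $\operatorname{pr}_I(X*D_i)*C_i$. By uniqueness of the filtration, $c_i(X)\simeq\operatorname{pr}_I(X*D_i)$.

Now apply the exact functor $\tau\colon\mathcal K\to D^b(kL)$ given by
$$\tau(Z)=\int_{g\in\mathcal B}(Z*A)(g,\dot wF(g)).$$
The object $\tau(\mathrm{Av})$ is the integral of $A(g^{-1}u\dot wF(g))$ over $\mathbf U_I\times\mathcal B$. The variety $\{h\in\mathbf G\mid h^{-1}F(h)\in\mathbf U_I\dot w\}$ is a $G$-torsor over $\mathbf U_I$ and an affine space bundle over $Y_\lambda$. Pulling back to it and substituting $hg$ for $g$, we get
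$$\tau(\mathrm{Av})\simeq R\Gamma_c(Y_\lambda)\otimes_{kG}\operatorname{ch}_G(A).$$

In $\tau(D_i\boxtimes C_i)$ we may substitute $F_w(l)$ for $l$, since $F_w$ is a universal homeomorphism. This gives
$$\int_l\int_g(C_i*A)(\dot wF(l^{-1}g))\otimes D_i(g^{-1}F_w(l)).$$
The second factor is $\mathbf U_I$-equivariant in $g$, so the first may be replaced by its average over $\mathbf U_I$. All positive roots made negative by $w$ occur in $F(\mathbf U_I)$, so this average is $(\phi C_i)(l^{-1}g)$. The integral is therefore $\operatorname{ch}_L\operatorname{pr}_I(\phi C_i*D_i)$, as required. ∎

### 4.3. The bound
Call $\chi\in\mathcal E(\mathbf L)$ *strongly cuspidal* if it occurs in no cohomology group $H^{\mathbf L}_z$ attached to a proper $d$-split Levi subgroup of $\mathbf L$. Put
$$\Pi_L=\bigoplus_{u\in W_I}H^*_c(Y^{\mathbf L}(u)).$$
This module contains every irreducible character of $L$ and is invariant under $N_G(\mathbf L)$. Homomorphisms below need not preserve degrees.

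**Proposition 4.2.** *Let $\chi$ be strongly cuspidal. Let $\mathbf M$ be $d$-split with $\dim\mathbf M\le\dim\mathbf L$, and let $\mu\in V^\circ_{\mathbf M}$. Then*
$$\dim\operatorname{Hom}_G(H_\lambda(\chi),H_\mu(\Pi_M))\le\bigl|\{g\in G\mid{}^g\mathbf M=\mathbf L\}/M\bigr|\cdot\dim\operatorname{Hom}_L(\chi,\Pi_L).$$

*Proof.* The case $\mathbf L=\mathbf G$ is clear, so assume $\mathbf L\ne\mathbf G$. Let $(I,w,x)$ and $(J,w',y)$ be the standard data of $\lambda$ and $\mu$, chosen so that (G1) and (G2) hold. By transitivity,
$$H_\mu(\Pi_M)=\bigoplus_{u\in W_J}H_c^*(Y(uw')).$$
Fix $u\in W_J$. Apply Proposition 4.1 to $A=\nabla_{uw'}$ and the basis of Proposition 3.6. We must bound the multiplicity of $\chi$ in the duals of the objects $\operatorname{ch}_L(c_i(\phi C_i))$.

On braids, $\phi(\beta)=\sigma_L^{-1}\beta\,\underline u\,\underline w'\sigma$. Consider the isometry $\Phi(z)=\sigma_L^{-1}z\cdot\theta$. By (4.1) it fixes $x$, and $\Phi(\beta y)=\phi(\beta)y$. The same identity holds for $y^\dagger$.

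Hence $\phi$ preserves both filtrations and permutes the double cosets of straight braids. Only a double coset $\xi$ fixed by $\phi$ can contribute. Let $\beta,\gamma,K$ be attached to such a $\xi$.

*Suppose that $K\ne I$.* Put $z=\gamma(\epsilon)$. There is $\alpha\in\mathrm{Br}_I$ with $\Phi\gamma=\alpha\gamma$, and then $\phi(\beta\,\mathrm{Br}_J)=\alpha\beta\,\mathrm{Br}_J$. By Proposition 3.6, the coefficients lie in $\Delta_\alpha*\mathcal H_K$. This category is generated by the $\Delta_{\alpha_1}$ with $\alpha_1\in\mathrm{Br}_I$ and $\alpha_1z=\Phi z$.

For such $\alpha_1$, put $\alpha_2=\sigma_L\alpha_1\sigma_L^{-1}$. Then $\operatorname{ch}_L\Delta_{\alpha_1}\simeq\operatorname{ch}_L\Delta_{\alpha_2}$ and $\alpha_2\sigma_Lz=z\cdot\theta$. Let $w_1$ be the minimal element of $W_K\bar\alpha_2$. The triple $(K,w_1,\bar z)$ is the standard form of a proper $d$-split Levi subgroup of $\mathbf L$ with an admissible vector.

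Comparing with (4.1) for $z$ gives $\alpha_2\in\mathrm{Br}_K\underline w_1$. So $\Delta_{\alpha_2}\in\langle\nabla_{tw_1}:t\in W_K\rangle$. By transitivity and strong cuspidality, $\chi$ does not occur in $H^*_c(Y^{\mathbf L}(tw_1))$. Thus $\xi$ contributes nothing.

*Suppose that $K=I$.* By the assumption on dimensions, $K'=J$, and $\xi$ gives one basis element. Its minimal representative $v$ maps the simple roots of $J$ to those of $I$. The double coset is fixed exactly when $w\sigma v=vw'\sigma$. By Lang's theorem, the number of such $v$ is the cardinality in the statement.

With $\nu$ as in §4.1, choose for $\beta$ the braid of the segment $[\lambda+\nu,v\mu+\nu]$. Moving $\nu$ shows that conjugation by $\beta$ acts on the generators of $\mathrm{Br}_J$ as $v$ acts on $J$. The homotopy $e^{it}[\lambda,v\mu]+\nu$, $0\le t\le\theta$, shows that $\beta\underline w'\sigma=\sigma_L\beta$.

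Therefore $\phi(\beta)=\underline{u'}\beta$, where $u'\in W_I$ is the conjugate of $u$ by $(w\sigma)^{-1}v$. The diagonal coefficient is $\nabla_{u'}$. Summing over $u$, we find that $\xi$ contributes $\dim\operatorname{Hom}_L(\chi,\Pi_L)$. ∎

**Corollary 4.3.** *If $\chi$ is strongly cuspidal, then $\dim\operatorname{End}_GH_\lambda(\chi)\le|W_\chi|$. If equality holds, then $H_\lambda(\chi)$ is disjoint from $H_\lambda(\chi')$ for every $\chi'\in\mathcal E(\mathbf L)$ not conjugate to $\chi$ under $N_G(\mathbf L)$.*

*Proof.* Take $\mathbf M=\mathbf L$. The conjugates of $\chi$ have equal positive multiplicities in $\Pi_L$. By §2.1 they give isomorphic $G$-modules. ∎

## 5. A Basis of Braid Operators

**Theorem 5.1.** *Let $\chi$ be strongly cuspidal. Suppose that the segments $[\lambda,v\mu]$, for $v\in W_\chi$, lie in $V^\circ_{\mathbf L}$. Then the operators $T_{[\lambda,v\mu]}$ form a basis of $\operatorname{Hom}_G(H_\mu(\chi),H_\lambda(\chi))$.*

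By Corollary 4.3 it suffices to prove linear independence. We use induction on $\dim\mathbf G$.

The local system is invariant under translation by $V_{\mathbf G}$ and under positive scaling. We may therefore work on the unit sphere of the orthogonal complement $V$ of $V_{\mathbf G}$ in $V_{\mathbf L}$. There segments become geodesic arcs, and every point $z$ has $\mathbf M_z\ne\mathbf G$. The case $V=0$ is trivial. Note that $\operatorname{str}(1)=R_{\mathbf L}^{\mathbf G}\chi(1)\ne0$.

### 5.1. Rank one
Suppose $\dim V=1$. Put $e=|W_\chi|$, and let $T$ be the operator of rotation through $2\pi/e$. Lemma 2.1, averaged over $L$, gives
$$\operatorname{str}(T^j)=0\qquad(0<j<e).\tag{5.1}$$
So the matrix $(\operatorname{str}T^{i-j})_{0\le i,j<e}$ is triangular and invertible. Hence $1,T,\dots,T^{e-1}$ are independent. Up to scalars and a common invertible factor, these are the operators of the theorem.

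It also follows that $H_\lambda(\chi)$ is multiplicity free, and that $T$ has distinct eigenvalues on its $e$ constituents.

### 5.2. Short loops
Now suppose $\dim V\ge2$. For a path $\gamma$ from $\lambda$ to a point of $-W_\chi\lambda$, let $\gamma^+$ denote $\gamma$ followed by the rotation through $\pi$.

**Lemma 5.2.** *If $\gamma$ has length less than $\pi$, then $\operatorname{str}T_{\gamma^+}=0$.*

*Proof.* Let $\vartheta\notin\pi\mathbb Q$ be close to $\pi$. By a loop we mean a pair $(\gamma,v)$, where $v\in W_\chi$ and $\gamma$ is a path parametrized by $\mathbb R$ with $\gamma(s+1)=e^{-i\vartheta}v\gamma(s)$. Its length is the length of one period.

Call a loop bad if it avoids the hyperplanes and the path $\gamma|_{[0,1]}$, followed by rotation through $\vartheta$, gives an operator with $\operatorname{str}\ne0$. This condition is invariant under homotopy and under shifts of the parameter. It suffices to show that every bad loop has length at least $\pi-|\pi-\vartheta|$, for then we can let $\vartheta\to\pi$.

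Suppose that the infimum $r$ of the lengths of bad loops is smaller. It is positive, since $e^{-i\vartheta}v$ fixes no nonzero vector. By the Arzelà–Ascoli theorem, there is a minimizing sequence of bad loops $\gamma_n$, of constant speed and with the same $v$, converging uniformly to an $r$-Lipschitz loop $\gamma$.

Fix $s$, and put $z=\gamma(s)$. Take a small $\epsilon$, and perturb the $\gamma_n$ so that the points $\gamma_n(s\pm\epsilon)$ are generic. By (2.2) and the induction hypothesis for $\mathbf M_z$, the operator of $\gamma_n|_{[s-\epsilon,s+\epsilon]}$ is a linear combination of the operators of the arcs
$$[\gamma_n(s-\epsilon),\,u\gamma_n(s+\epsilon)],\qquad u\in W_\chi,\quad uz=z .$$
Substitute one of these arcs, and apply $u$ to the rest of the period. At least one of the resulting loops is bad.

Pass to a subsequence with $u$ constant. Minimality of $r$ forces $\gamma(s-\epsilon)$ and $u\gamma(s+\epsilon)$ to be at distance $2r\epsilon$. Hence $\gamma$ is a geodesic of speed $r$ on either side of $s$, and applying $u$ after time $s$ removes the corner at $s$, if there is one.

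So $\gamma$ has finitely many corners in a period, and we can remove them one at a time. We may therefore assume that $\gamma$ is a great circle:
$$\gamma(s)=e^{irs}z_++e^{-irs}z_-,\qquad vz_\pm=e^{i(\vartheta\pm r)}z_\pm .$$
Since $e^{2i\vartheta}$ is not a root of unity, only one of $z_\pm$ is nonzero. Call it $z$. Then $vz=e^{it}z$ with $t=\vartheta\pm r\in(0,2\pi)$.

For large $n$, the path $\gamma_n|_{[0,1]}$ followed by rotation through $\vartheta$ stays close to a rotation of $z$ of total angle $t$. Put $\mathbf M=\mathbf M_z$, and let $\dot v\in N_\chi$ represent $v$. By (2.2), the alternating trace of this path is
$$\frac1{|M|}\sum_{m\in M}\operatorname{str}\bigl(T(\text{rotation through }t,\ \dot vm),H_z\bigr)\,\operatorname{str}(T'm),$$
for an operator $T'$ on $H^{\mathbf M}_{\gamma_n(0)}(\chi)$. Every term vanishes by Lemma 2.1. This contradicts the badness of $\gamma_n$. ∎

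**Lemma 5.3.** *If $\gamma$ is a great semicircle from $\lambda$ to $-\lambda$ avoiding the hyperplanes, then $\operatorname{str}T_{\gamma^+}\ne0$.*

*Proof.* This holds for the clockwise rotation, since $T_{\gamma^+}$ is then a nonzero scalar. Join that semicircle to $\gamma$ by a generic family of semicircles. The family crosses one hyperplane $\mathfrak h$ at a time. At a crossing, the angle turned about $\mathfrak h$ changes between $-\pi$ and $\pi$.

By §5.1 for $\mathbf M_{\mathfrak h}$, a meridian satisfies a polynomial of degree $e=e_{\mathfrak h}$ with nonzero constant term. So the operators before and after the crossing are nonzero multiples of each other, modulo the operators of paths turning through $-\pi+2\pi j/e$ with $0<j<e$.

These last paths have a corner at $\mathfrak h$. Cutting it gives paths of length less than $\pi$, to which Lemma 5.2 applies. ∎

### 5.3. The Gram matrix

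*End of the proof of Theorem 5.1.* Perturb $\mu$ so that the angles $\eta_v=\angle(\lambda,v\mu)$ are distinct. Put $T_u=T_{[\lambda,u\mu]}$ and $T'_v=T_{[\mu,-v^{-1}\lambda]^+}$.

The product $T_uT'_v$ is $T_{\gamma^+}$ for a path $\gamma$ of length $\eta_u+\pi-\eta_v$. If $\eta_u<\eta_v$, its alternating trace is zero by Lemma 5.2. If $u=v$, then $\gamma$ is a great semicircle, and the alternating trace is nonzero by Lemma 5.3. Thus the matrix $(\operatorname{str}T_uT'_v)$ is invertible, and the $T_u$ are independent. ∎

**Corollary 5.4.** *A character is $d$-cuspidal if and only if it is strongly cuspidal. Parts 1 and 2 of Theorem 1.1 hold, and so does the first assertion of Theorem 1.3.*

*Proof.* Let $\chi$ be strongly cuspidal. By Theorem 5.1, the braid operators span $\operatorname{End}_GH_\lambda(\chi)$, which has dimension $|W_\chi|$. They preserve degrees, so no character occurs in two degrees. In particular there is no cancellation in $R^{\mathbf G}_{\mathbf L}\chi$.

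Given $\rho\in\mathcal E(\mathbf G)$, choose $\mathbf L$ minimal such that $\rho$ occurs in some $H_\lambda(\chi)$. By (2.2), $\chi$ is strongly cuspidal, so $\rho$ is a constituent of $R^{\mathbf G}_{\mathbf L}\chi$. If $\rho$ is $d$-cuspidal, then $\mathbf L=\mathbf G$, and $\rho$ is strongly cuspidal. The converse is clear.

The pair $(\mathbf L,\chi)$ attached to $\rho$ is unique up to conjugacy, by Proposition 4.2 and Corollary 4.3. ∎

## 6. Hecke Algebras and Parametrizations

We use the freeness theorem: over a field of characteristic zero, the generic Hecke algebra of a complex reflection group $W_1$, as defined in [BMR], is free of rank $|W_1|$ over its ring of Laurent polynomials (cf. [Et]).

### 6.1. The presentation
Let $(\mathbf L,\chi)$ be $d$-cuspidal. Let $s_{\mathfrak h}\in W_\chi$ be the rotation through $2\pi/e_{\mathfrak h}$ about $\mathfrak h$. The stabilizer of $\mathfrak h$ centralizes $s_{\mathfrak h}$, so it acts on a lift of $s_{\mathfrak h}$ in $\widehat W$ through a character. Let $f_{\mathfrak h}$ be the order of this character; it divides $e_{\mathfrak h}$. Put
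$$W_1=\langle s_{\mathfrak h}^{f_{\mathfrak h}}\rangle\trianglelefteq W_\chi .$$
The pointwise stabilizer of $\mathfrak h$ in $W_1$ has order $e'_{\mathfrak h}=e_{\mathfrak h}/f_{\mathfrak h}$. This follows by considering the action of $W_1$ on the product of the linear forms defining the $W_\chi$-conjugates of $\mathfrak h$.

By the definition of $f_{\mathfrak h}$, the elements $s_{\mathfrak h}^{f_{\mathfrak h}}$ have lifts in $\widehat W$ of order $e'_{\mathfrak h}$ which are permuted by conjugation. Applying the Zariski–van Kampen theorem to the discriminant shows that $W_1$ is presented by its distinguished reflections, subject to order relations and conjugation relations. So these lifts give an embedding of $W_1$ as a normal subgroup of $\widehat W$. Likewise $B_1=\pi_1(V^\circ_{\mathbf L}/W_1)$ embeds as a normal subgroup of $\widehat B$.

Let $R$ be the ring of Laurent polynomials over $k$ in variables $\mathbf u_{\mathfrak h,j}$, for $0\le j<e'_{\mathfrak h}$, depending only on the $W_\chi$-orbit of $\mathfrak h$. Write $R\widehat B$ for the group algebra in which the central $k^\times$ is identified with the scalars. Let $\mathsf H$ be its quotient by the relations
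$$\prod_j(T'_{\mathfrak h}-\mathbf u_{\mathfrak h,j})=0,$$
where $T'_{\mathfrak h}$ runs over the meridians of $\mathfrak h$ in $B_1$.

**Lemma 6.1.** *The algebra $\mathsf H$ is a crossed product of a Hecke algebra of $W_1$ with $W_\chi/W_1$. It is free over $R$ of rank $|W_\chi|$.*

*Proof.* The relations generate a $\widehat B$-stable ideal of $RB_1$. So $\mathsf H$ is a crossed product of the quotient of $RB_1$ with $W_\chi/W_1$.

The space $V^\circ_{\mathbf L}/W_1$ is the complement of a hypersurface in an affine space. Hence the abelianization of $B_1$ is free on the classes of meridians. After twisting by a linear character of $B_1$, the relations with $e'_{\mathfrak h}=1$ become $T'_{\mathfrak h}=1$. They reduce $B_1$ to the braid group of $W_1$, and the other relations define its Hecke algebra. ∎

*Proof of part 3 of Theorem 1.1.* Let $T_{\mathfrak h}\in\widehat B$ be a lift of a meridian, with $T_{\mathfrak h}^{f_{\mathfrak h}}=T'_{\mathfrak h}$. By §5.1 and (2.2), its minimal polynomial on $H_\lambda(\chi)$ has $e_{\mathfrak h}$ distinct nonzero roots.

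Every element of the stabilizer of $\mathfrak h$ is the image of a braid that runs along $\mathfrak h$ and commutes with the meridian. So the set of roots is stable under multiplication by $f_{\mathfrak h}$-th roots of unity. The minimal polynomial is therefore a polynomial of degree $e'_{\mathfrak h}$ in $T'_{\mathfrak h}$.

It follows that a specialization of $\mathsf H$ maps onto $\operatorname{End}_GH_\lambda(\chi)$. Both algebras have dimension $|W_\chi|$, so the map is an isomorphism. ∎

### 6.2. Compatibility with Lusztig induction

*End of the proof of Theorem 1.3.* The specialization $\mathbf u_{\mathfrak h,j}\mapsto\exp(2\pi ij/e'_{\mathfrak h})$ turns $\mathsf H$ into the twisted group algebra $k\widehat W$. Its simple modules are the spaces $\operatorname{Hom}_L(\psi,\chi)$ for $\psi\in\operatorname{Irr}(N_\chi\mid\chi)$. The simple modules of $\operatorname{End}_GH_\lambda(\chi)$ are the spaces $\operatorname{Hom}_G(\rho,H_\lambda(\chi))$ for $\rho\in\mathcal E(\mathbf G,(\mathbf L,\chi))$.

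For a $d$-split $\mathbf M\supset\mathbf L$, define $\mathsf H^{\mathbf M}$ from the hyperplanes containing $V_{\mathbf M}$, keeping the same $f_{\mathfrak h}$, lifts and variables. The arguments of §6.1 apply to it. Loops near a point $z\in V^\circ_{\mathbf M}$ give a homomorphism $\mathsf H^{\mathbf M}\to\mathsf H$.

Extend the two specializations to the integral closure of $R$ in a common splitting field. Tits' deformation theorem [GP, Theorem 7.4.6] gives bijections $\psi\mapsto\rho_\psi$ for all $\mathbf M$. They are defined by specializing character values, so they preserve restriction multiplicities.

By (2.2), the multiplicity of $\rho_\psi$ in $H_z(\rho_{\psi'})$ is the restriction multiplicity for the endomorphism algebras. It therefore equals $\langle\psi,\operatorname{Ind}\psi'\rangle$.

Let $j(\psi)$ be the unique degree in which $\rho_\psi$ occurs in $H_\lambda(\chi)$, and define $j(\psi')$ in the same way for $\mathbf M$. By (2.2), all the copies of $\rho_\psi$ in $H_z(\rho_{\psi'})$ lie in degree $j(\psi)-j(\psi')$. Hence the maps $\psi\mapsto(-1)^{j(\psi)}\rho_\psi$ have the required property. ∎

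## 7. Unipotent Characters

### 7.1. Generic properties
We recall two known results. Unipotent characters are labelled independently of $q$, and their degrees are values of polynomials $\operatorname{Deg}_\rho(x)$.

**(U1)** (cf. [BMM, §3 and Theorems 1.33, 5.24], [GM, §4.6].) Let $(\mathbf L,\chi)$ be a unipotent $d$-cuspidal pair. Then $W_\chi$ is a reflection group on $V_{\mathbf L}$. The multiplicities $m_\rho$ of the constituents of $R^{\mathbf G}_{\mathbf L}\chi$ are independent of $q$, and up to sign they are the character degrees of $W_\chi$. The rational function $\operatorname{Deg}_\rho/\sum_{\rho'}m_{\rho'}\operatorname{Deg}_{\rho'}$ has the value $m_\rho/|W_\chi|$ at $\zeta$.

**(U2)** (cf. [L2, Chapter 11], [DM1, Chapter III], [GM, Chapter 4].) Let $\delta$ be the order of $\sigma$ on $W$. The eigenvalues of $F^\delta$ on $\operatorname{Hom}_G(\rho,H_c^*(X(w)))$ have the form $\omega_\rho q^{j/2}$, where $\omega_\rho$ is a root of unity depending only on the label of $\rho$. The alternating multiplicity of each $j$ is independent of $q$.

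### 7.2. The parameters

*Proof of Theorem 1.2.* By (U1), some constituent has multiplicity $\pm1$. So $\widehat B$ has a linear character that is the identity on $k^\times$. This forces $f_{\mathfrak h}=1$ for all $\mathfrak h$, and $W_1=W_\chi$. By Theorem 1.1, the endomorphism algebra is a Hecke algebra of $W_\chi$.

It remains to find the eigenvalues of a meridian $T$, up to a common factor. Put $\mathbf M=\mathbf M_{\mathfrak h}$ and $e=e_{\mathfrak h}\ge2$. Let $u_\rho$ be the eigenvalue of $T$ on a constituent $\rho$ of $R_{\mathbf L}^{\mathbf M}\chi$, and put
$$b_\rho(x)=m_\rho\operatorname{Deg}_\rho(x)\Big/\sum_{\rho'}m_{\rho'}\operatorname{Deg}_{\rho'}(x).$$
Equation (5.1) and Lagrange interpolation give
$$\sum_\rho b_\rho(q)u_\rho^j=0\quad(0<j<e),\qquad b_\rho(q)^{-1}=\prod_{\rho'\ne\rho}(1-u_\rho/u_{\rho'}).\tag{7.1}$$

For unipotent characters, our constructions pass to the adjoint group and are compatible with products. Exactly one $F$-orbit of simple factors of $\mathbf M$ is not contained in $\mathbf L$, and we may discard the others. Let $r$ be the length of this orbit, and let $\delta=r\delta_1$ be the order of the diagram automorphism on it.

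*Step 1: Frobenius.* In standard form, take $\dot w$ fixed by $F^\delta$. The endomorphism $F^\delta$ of $Y^{\mathbf M}_\lambda$ is then $r_{\delta\theta}$ followed by a right translation. It acts on $L$ as a field automorphism, which fixes the unipotent characters. So it acts on $H^{\mathbf M}_\lambda(\chi)$ as a scalar multiple of $T^m$, where $m=e\delta/d$.

For $u\in W_I$, transitivity and Corollary 5.4 give
$$\operatorname{Hom}_M(\rho,H^*_c(X(uw)))=\bigoplus_{\chi'}\operatorname{Hom}_M(\rho,H_\lambda^{\mathbf M}(\chi'))\otimes\operatorname{Hom}_L(\chi',H_c^*(X^{\mathbf L}(u))),$$
where $\chi'$ runs over the $N_M(\mathbf L)$-conjugates of $\chi$. The transport isomorphisms between the $H_\lambda^{\mathbf M}(\chi')$ commute with $F^\delta$ up to scalars.

As a virtual $F^\delta$-module, the right side is therefore $m_\rho$ times the twist by $u_\rho^m$ of a virtual module independent of $\rho$. The latter has nonzero dimension for some $u$, because $\sum\chi'$ has nonzero uniform projection. By (U2), each $(u_\rho/u_{\rho'})^m$ is a root of unity times a rational power of $q$, both independent of $q$.

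*Step 2: a generic solution.* There are only finitely many ways to extract the $m$-th roots, so one of them occurs for infinitely many $q$. It gives monomials $\tilde u_\rho(x)$, with rational exponents and roots of unity as coefficients, that satisfy (7.1) identically in $x$.

Compare the sum of valuation and degree on the two sides of the second identity. It shows that the exponent of $\tilde u_\rho$ is $-(a_\rho+A_\rho)/e$, up to a common constant, which we remove.

By (U1), $b_\rho(\zeta)=1/e$. Hence the first $e-1$ power sums of the $\tilde u_\rho(\zeta)$ vanish, for any choice of $\zeta^{1/e}$. These numbers are therefore the $e$-th roots of unity, up to a common factor. So the $\tilde u_\rho(q)$ have the form stated in the theorem. They are distinct by (7.1).

For arbitrary $q$ we can rescale $T$ so that $u_\rho=\varepsilon_\rho\tilde u_\rho(q)$, where $\varepsilon_\rho^m=1$ and one $\varepsilon_\rho$ equals $1$. If $e=2$, then (7.1) forces both to be $1$. Assume now that $e>2$.

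*Step 3: every $\varepsilon_\rho$ is $\pm1$.* Let $d_1$ be the order of $\zeta^r$. The relative Weyl group acts faithfully on a line defined over $\mathbb Q(\zeta^r)$, so $e$ divides $\operatorname{lcm}(2,d_1)$. In particular $d_1\ge3$.

Let $\delta_G\le3$ be the order of the diagram automorphism of $\mathbf G$. Then $\delta$ divides $\operatorname{lcm}(d,\delta_G)$. Indeed, modulo the center, this power of $q^{-1}F$ acts on the cocharacters of a maximal torus of $\mathbf L$ as an element of the Weyl group. That element fixes $V_{\mathbf M}$, so it belongs to the Weyl group of $\mathbf M$.

We distinguish three cases.

- Suppose $\delta_1=3$. The only unipotent series of ${}^3D_4$ of relative rank one has $d_1=12$ and $e=4$ (cf. [BMM]). Then $m=1$.
- Suppose $\delta_1\le2$ and $\delta\mid d$. Then $\delta_1\mid d_1$, and $m=e\delta_1/d_1\le2$.
- Suppose $\delta_1\le2$ and $\delta\nmid d$. Since every relevant $d\ge3$ for ${}^3D_4$ is divisible by $3$, we have $\delta_G=2$ and $d$ odd. Then $m$ is a power of $2$.

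Only the last case needs further argument. By Zsigmondy's theorem there is a prime $\ell_0$ modulo which $q$ has order $d$. It satisfies $\ell_0>2d\ge e$. Work at a place above $\ell_0$ at which $q\equiv\zeta$.

By Step 2, the $\tilde u_\rho(q)^e$ are mutually congruent, and $b_\rho(q)^{-1}\equiv e$. By (7.1) and Newton's identities, the $u_\rho^e$ are mutually congruent too. Hence $\varepsilon_\rho^e=1$. Since $\gcd(m,e)\le2$, we get $\varepsilon_\rho=\pm1$.

*Step 4: the signs only permute the eigenvalues.* After replacing $T$ by $-T$ if necessary, the set $\Sigma=\{\rho:\varepsilon_\rho=-1\}$ has at most $e/2$ elements. Subtracting the two systems (7.1), we get
$$\sum_{\rho\in\Sigma}b_\rho(q)\tilde u_\rho(q)^j=0$$
for the $\lfloor e/2\rfloor$ odd integers $j<e$. By the Vandermonde determinant in the squares $\tilde u_\rho(q)^2$, the set $\Sigma$ is a union of pairs with opposite values of $\tilde u_\rho(q)$. Therefore $\{u_\rho\}=\{\tilde u_\rho(q)\}$. ∎

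### 7.3. Classical groups

**Example 7.1.** Let $\mathbf G=\mathrm{Sp}_{2n}$ or $\mathrm{SO}_{2n+1}$, and put $e=\operatorname{lcm}(2,d)$. A unipotent $d$-cuspidal pair is given by a symbol $\Lambda$ of rank $n-ae/2$. The symbol has no $d$-hook if $d$ is odd, and no $d/2$-cohook if $d$ is even. In both cases $W_\chi=G(e,1,a)$ (cf. [BMM]).

By Theorem 1.2, the endomorphism algebra is an Ariki–Koike algebra with generators $T_0,\dots,T_{a-1}$. For $j\ge1$ we have $(T_j-Q)(T_j+1)=0$, where $Q=q^d$ if $d$ is odd and $Q=-q^{d/2}$ if $d$ is even. The eigenvalues of $T_0$ are indexed by the $e$ symbols obtained from $\Lambda$ by adding one hook or cohook.

**Example 7.2.** Let $\mathbf G=\mathrm{Sp}_4$ and $d=4$. In the notation of [Pa], the series of the trivial character consists of the symbols
$$\tbinom{2}{-},\qquad\tbinom{2,0}{1},\qquad\tbinom{-}{2,1,0},\qquad\tbinom{2,1,0}{2,1}.$$
Their signed degrees are $1$, $-\frac12q(q+1)^2$, $\frac12q(q-1)^2$ and $q^4$. The values of $a+A$ are $0,4,4,8$. The corresponding solution of (7.1) is proportional to $(q^2,q,-q,1)$, in agreement with [L1].
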